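# The classification of weak local Oort groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of characteristic $p$. We determine the finite groups that have a faithful action on $k[[y]]$ which lifts to characteristic zero. This solves Matignon's inverse Galois problem for the local lifting problem. In particular, every finite $p$-group has such an action. The list differs from the one suggested by Chinburg, Guralnick and Harbater. The actions are built by adapting the Moore-determinant construction of Elder and Keating to families.

## 1. Introduction

Fix an algebraically closed field $k$ of characteristic $p>0$. A faithful action of a finite group $G$ on $k[[y]]$ by $k$-automorphisms *lifts* if it is the reduction of an action on $\mathcal O[[y]]$ by $\mathcal O$-automorphisms, where $\mathcal O$ is a complete discrete valuation ring of characteristic $0$ with residue field $k$. The group $G$ is a *weak local Oort group* for $k$ if at least one faithful action lifts.

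Any finite group acting faithfully on $k[[y]]$ has the form
$$G=P\rtimes C,\qquad P\text{ a }p\text{-group},\quad C\text{ cyclic of order }m\text{ prime to }p .$$
Matignon [Ma] posed the determination of the weak local Oort groups as the "inverse Galois problem" for the local lifting problem.

### Previous results

The following groups were known to be weak local Oort groups.

* Cyclic groups. Here every action lifts, by the Oort conjecture, proved by Obus–Wewers [OW] and Pop [Po].
* Elementary abelian $p$-groups (Matignon [Ma]).
* For $p=2$, the dihedral group of order $8$ (Brewis [Br]; Weaver [We] showed that every action lifts) and $A_4$ (announced by Bouw; see [O3]).
* The groups $\mathbb Z/p^n\rtimes\mathbb Z/m$ with $\mathbb Z/m$ acting faithfully (Obus [O1, Cor. 1.20]). This settles the problem for cyclic $P$. The recent papers [DV] and [KR] also concern cyclic $P$.

In the other direction, Green and Matignon [GM] showed that every abelian subgroup of a weak local Oort group is cyclic or a $p$-group. Chinburg, Guralnick and Harbater [CGH, Thm. 1.8] strengthened this by showing that $G$ must be a *GM group*. They asked whether every GM group is a weak local Oort group ([CGH, Question 1.9]; see also [HOPS, §9]).

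The special case "Is every $p$-group a weak local Oort group?" is [O2, Question 8.3], and the case of dihedral $2$-groups is conjectured there. To my knowledge, no nonabelian $p$-group with $p$ odd was known to be a weak local Oort group.

### New results

A chief factor of $G$ inside $P$ is a simple $\mathbb F_p[C]$-module on which $P$ acts trivially. For a character $\chi:C\to k^\times$, let $V_\chi$ be the finite field $\mathbb F_p(\chi(C))\subset k$, with $C$ acting by multiplication through $\chi$. It is a simple $\mathbb F_p[C]$-module.

**Theorem A.** *The group $G=P\rtimes C$ is a weak local Oort group for $k$ if and only if both of the following hold.*

**(a)** *For every $x\in C\setminus\{1\}$, the centralizer $C_P(x)$ is cyclic.*

**(b)** *There is a faithful character $\chi:C\to k^\times$ such that every chief factor of $G$ inside $P$ is isomorphic to the trivial module $\mathbb F_p$ or to $V_\chi$.*

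*When they hold, some faithful action lifts over a finite extension of the Witt ring $W(k)$.*

Both conditions are automatic when $C=1$.

**Corollary B.** *Every finite $p$-group is a weak local Oort group for $k$.*

Theorem A also covers, for example, $\mathrm{SL}_2(\mathbb F_3)$ for $p=2$, and $\mathbb F_q\rtimes\mathbb F_q^\times$ for every power $q$ of $p$. It answers the question of [CGH] negatively.

**Corollary C.** *For every $p$ there is a GM group that is not a weak local Oort group.*

*Proof.* Let $m$ be a product of two distinct primes greater than $p$. Then $(\mathbb Z/m)^\times$ is not cyclic, so it is not generated by $p$. Hence there are faithful characters $\chi,\chi'$ with $V_\chi\not\cong V_{\chi'}$. The group $(V_\chi\oplus V_{\chi'})\rtimes C$ violates (b). Since $\gcd(m,p-1)=1$, the GM condition [CGH, Def. 1.7] only requires that $C_P(x)=C_P(C)$ be cyclic for all $1\ne x\in C$. Here these centralizers are trivial. ∎

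### Method

Elder and Keating [EK1] treat a cyclic $p^n$-extension as a perturbation of an elementary abelian one. The Witt vector carries, which encode the group law, become an error term. A Moore determinant then gives a single generator on which the group acts by translations up to a small error. In [EK2] they extend this to all $p$-groups, in order to study Galois module structure.

We use this idea over a base of higher dimension to construct an action on $k[[s]][[y]]$ whose generic fibre has only cyclic inertia groups. The Oort conjecture then implies that the special fibre lifts. This last step is Pop's method of equicharacteristic deformation [Po], also used in [O1], [We] and [KR].

The model case is the additive group $G=\mathbb F_q$ acting by $Y\mapsto Y+sz+tz^p$ on
$$k[[s,t,Y]]\Big/\Big(\prod_{z\in\mathbb F_q}(Y-sz-tz^p)-t\Big)=k[[s,Y]].$$
Where $s\neq0$, the polynomial $sz+tz^p$ has at most $p$ roots, so the inertia groups are cyclic.

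In general we add one chief factor at a time by an equation $\Psi(Y)=y+w$. Here $\Psi$ is a quotient of Moore determinants, and $w$ is a small error term that accounts for the group extension. Two further ingredients keep the inertia cyclic. First, the new translations vanish along a component of the old ramification locus only when the group extension forces them to. Second, the induction carries free parameters, through which the earlier layers are adjusted to fit the later ones.

We do not decide which individual actions lift, and the ring $\mathcal O$ we obtain is not explicit.

## 2. The conditions are necessary

Suppose that $G$ acts on $\mathcal O[[y]]$, faithfully modulo a uniformizer $\pi$. Put $f_g=g^{-1}(y)$. Then $f_{gh}=f_g\circ f_h$ and $f_g(0)\in\pi\mathcal O$. Moreover $f_g'(0)\equiv1\pmod\pi$ exactly when $g\in P$.

Since $m$ is invertible in $\mathcal O$, averaging lets us choose $y$ so that $f_x=\theta(x)y$ for $x\in C$, where $\theta:C\to\mathcal O^\times$ is a character. Its reduction $\chi$ is faithful. We have
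$$f_{xgx^{-1}}(0)=\theta(x)f_g(0)\qquad(x\in C,\ g\in P).\tag{1}$$

For $i\ge1$ let $P_i=\{g\in P: f_g(0)\in\pi^i\mathcal O\}$, so that $P_1=P$. For $g,h\in P_i$,
$$f_{gh}(0)\equiv f_g(0)+f_h(0)\pmod{\pi^{i+1}}.$$
Thus $P_i$ is a subgroup, and $g\mapsto \pi^{-i}f_g(0)\bmod\pi$ is a homomorphism $P_i\to k$ with kernel $P_{i+1}$. By (1), each $P_i$ is $C$-stable, and $P_i/P_{i+1}$ embeds in $k$ with $C$ acting through $\chi$. So $P_i/P_{i+1}$ is a direct sum of copies of $V_\chi$.

For large $i$, the group $P_i$ equals $P_\infty=\{g\in P:f_g(0)=0\}$. In characteristic zero, a power series $y+(\text{higher terms})$ of finite order is the identity. Hence $g\mapsto f_g'(0)$ embeds $P_\infty C$ in $\mathcal O^\times$, and $P_\infty C$ is cyclic. In particular $C$ centralizes $P_\infty$.

The Jordan–Hölder theorem for $P$ with operator group $C$ now gives (b). By (1), $C_P(x)\subset P_\infty$ for $1\neq x\in C$, which gives (a). ∎

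## 3. Reduction to characteristic $p$

Let a finite group $G$ act on a ring $A$. The *inertia group* of a prime $\mathfrak p$ is
$$I(\mathfrak p)=\{g\in G: g(a)-a\in\mathfrak p\text{ for all }a\in A\}.$$
It stabilizes $\mathfrak p$. If $A\to A'$ is equivariant and $\mathfrak p'$ has preimage $\mathfrak p$, then $I(\mathfrak p')\subset I(\mathfrak p)$.

Let $R=k[[s]]$. Call an action of $G$ on $R[[y]]$ by $R$-automorphisms *generically cyclic* if it is faithful modulo $s$ and $I(\mathfrak p)$ is cyclic for every prime $\mathfrak p$ not containing $s$. This property persists when $R$ is replaced by its integral closure in a finite extension of $k((s))$, which is again a power series ring over $k$.

We use three published results.

* **Katz–Gabber covers** [Ka, Thm. 1.4.1]. Every faithful action of $G$ on $k[[y]]$ is the local action of a $G$-cover of $\mathbb P^1_k$ that is totally ramified above $\infty$ and at most tamely ramified elsewhere.
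* **The local–global principle** [BM, Thm. 3.3.4]. Let $G$ act faithfully on a smooth projective curve over an algebraically closed field $k'$ of characteristic $p$. Consider deformations over Artinian local $W(k')$-algebras with residue field $k'$. The map from equivariant deformations of the curve to the product of the deformation functors of the local actions, one for each wildly ramified orbit, is smooth. Formal deformations of the curve algebraize by Grothendieck's existence theorem.
* **The Oort conjecture** [OW], [Po, Thm. 1.1]. For such a field $k'$, every faithful action of a finite cyclic group on $k'[[y]]$ lifts over a finite extension of $W(k')$.

The next proposition is a form of Pop's specialization argument.

**Proposition 3.1.** *The reduction modulo $s$ of a generically cyclic action $\rho$ lifts over a finite extension of $W(k)$.*

*Proof.* We may assume $P\ne1$. Take the Katz–Gabber cover of the reduction $\bar\rho$. Pull it back along a map $X_0\to\mathbb P^1$ that is étale above $\infty$, with $X_0$ of genus at least $2$, and normalize. We obtain a smooth $G$-curve $X$. It is connected, since $G$ permutes its components transitively and has a fixed point. Its genus is at least $2$. The points above $\infty$ have local action $\bar\rho$. All other stabilizers are tame, hence cyclic.

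For a noncyclic subgroup $J\subset G$, let $\mathfrak a_J\subset R[[y]]$ be the ideal generated by all $g(a)-a$ with $g\in J$. By hypothesis there is an $N$ with $s^N\in\mathfrak a_J$ for all such $J$. The same then holds for any action isomorphic to $\rho$ modulo $s^{N+1}$, because $s^N\in\mathfrak a_J+(s^{N+1})$ implies $s^N\in\mathfrak a_J$.

The local–global principle gives an equivariant smooth projective deformation $\mathcal X/R$ of $X$ whose local actions above $\infty$ agree with $\rho$ modulo $s^{N+1}$. For noncyclic $J$, the fixed scheme $\mathcal X^J$ is proper over $R$, and $s$ is nilpotent in its local ring at every closed point. So its generic fibre is empty.

Let $k'$ be an algebraic closure of $k((s))$. All stabilizers on $\mathcal X_{k'}$ are therefore cyclic. By the Oort conjecture and the local–global principle, the $G$-curve $\mathcal X_{k'}$ lifts over a finite extension $\mathcal O'$ of $W(k')$. Note that $\mathcal O'$ is a $W(k)$-algebra.

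Tricanonically embedded smooth curves of the genus of $X$, together with an action of $G$, are parametrized by a scheme $\mathcal H$ of finite type over $W(k)$. This follows from the Hilbert scheme construction and the finiteness of automorphism schemes [DM, §1]. Choose a tricanonical embedding of $\mathcal X$, and lift the induced embedding of $\mathcal X_{k'}$ to $\mathcal O'$. We see that a characteristic-zero point of $\mathcal H$ specializes to the point given by $\mathcal X_{k'}$, which in turn specializes to the $k$-point $\xi$ given by $X$. Hence $p$ is not nilpotent in $B=\widehat{\mathcal O}_{\mathcal H,\xi}$.

Let $\mathfrak q$ be maximal among the primes of $B$ not containing $p$. Then $(B/\mathfrak q)[1/p]$ is a field. So $B/\mathfrak q$ is a one-dimensional complete local domain with residue field $k$, and it is finite over $W(k)$. Its normalization $\mathcal O$ carries a lift of the $G$-curve $X$. Completing this lift at a point of $X$ above $\infty$ gives a lift of $\bar\rho$. ∎

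It remains to construct a generically cyclic action for every group satisfying (a) and (b).

## 4. Frames

Fix $C$ and a faithful character $\chi$. We regard $\chi$ as a character of each group $G=P\rtimes C$, with kernel $P$.

For a $k[G]$-module $M$ and $e\in\mathbb Z$, let $M(e)$ denote $M$ with the action
$$g*a=\chi(g)^e g(a).$$
An element has *weight $e$* if it is fixed in $M(e)$. Weights matter only modulo $m$, and in a ring they add under multiplication. The operator $\frac1m\sum_{x\in C}\chi(x)^ex$ projects the $P$-invariants onto the elements of weight $e$. For Corollary B one has $m=1$, and all weights and twists may be ignored.

Suppose $G$ acts on a $k$-algebra $A$ and $b_j\in A$ has weight $e'-ep^j$. Then the additive polynomial $\sum b_jX^{p^j}$ defines an equivariant homomorphism $A(e)\to A(e')$. We write $\partial$ for the coboundary in group cohomology, so $(\partial a)(g)=g*a-a$.

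**Definition 4.1.** Let $r\ge0$. An *$r$-frame* for $G$ consists of:

* a ring $A=R[[y,\mathbf u]]$, where $R=k[[s]]$ and $\mathbf u=(u_j,v_j)_{0\le j<r}$, with an action of $G$ by $R$-automorphisms;
* a nonzero $S\in R$ and an element $t$ of the maximal ideal $\mathfrak m_A$;
* a cocycle $c\in Z^1(G,A(1))$.

These must satisfy the following conditions.

**(F1)** The elements $t,u_j,v_j$ have weights $1$, $p^r-p^j$, $p^r-p^j-1$ respectively. The image of $t$ in $A/(s,\mathbf u)=k[[y]]$ is nonzero.

**(F2)** For all $g\in G$,
$$\chi(g)^{p^r}g(y)-y=\Phi(c(g)),\qquad\text{where }\ \Phi(X)=X^{p^r}+\sum_{j<r}(Su_j+tv_j)X^{p^j}.$$

**(F3)** The action on $A/(\mathbf u)=R[[y]]$ is generically cyclic.

**Theorem 4.2.** *If $G$ satisfies (a), and satisfies (b) with the character $\chi$, then $G$ has an $r$-frame for every $r\geq 0$.*

By (F3) and Proposition 3.1, this will complete the proof of Theorem A.

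### Substitution

Let $A=R[[y,\mathbf u]]$ be as above, and adjoin new variables $\mathbf u'$ of prescribed weights. For each variable $u$ in $\mathbf u$, choose an element $\alpha_u$ of the same weight in the square of the maximal ideal of $A[[\mathbf u']]$. It may involve $\mathbf u$.

The elements $s,y,\mathbf u'$ and the $u-\alpha_u$ form a regular system of parameters. Therefore
$$A'=A[[\mathbf u']]/(u-\alpha_u)_u=R[[y,\mathbf u']].$$
The group acts on $A'$, and $A\to A'$ is an equivariant local $R$-homomorphism sending $y$ to $y$. We call this the *substitution* $u=\alpha_u$. We use the same letters for elements of $A$ and their images in $A'$.

### Separating the ramification locus

Call a frame *separated* if there are a $G$-invariant element $\Delta\in\mathfrak m_A^2$, a finite $G$-set $\Sigma$ with cyclic stabilizers, and elements $F_a\in A$ for $a\in\Sigma$, with the following properties.

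**(S1)** $\Delta A=\prod_aF_aA$ and $g(F_a)A=F_{ga}A$. The $F_a$ are pairwise comaximal in $A[1/s]$.

**(S2)** $\Delta$ is divisible by $g(y)-y$ for every $g\ne1$, and $\Delta=\sum_{g\in G}g(\omega)$ for some $\omega\in A$.

**(S3)** Each of $t$ and $\Delta$ is congruent modulo $s$ to a unit times a power of $y$.

**Lemma 4.3.** *If $G$ has an $r$-frame, it has a separated $r$-frame.*

*Proof.* Put
$$\Delta=t^{2m}\prod_{g\ne g'}\big(g(y)-g'(y)\big),$$
where the product is over ordered pairs. This element is invariant, lies in $\mathfrak m_A^2$, and has nonzero image in $k[[y]]$. It satisfies (S2) with
$$\omega=\Delta\, y^{|G|-1}\Big/\prod_{g\ne1}(y-g(y)),$$
by the identity $\sum_{i=1}^n x_i^{n-1}/\prod_{j\ne i}(x_i-x_j)=1$.

After a finite extension of $R$, the image of $\Delta$ in $A/(\mathbf u)=R[[y]]$ is a unit times
$$F^0=\prod_{a\in\Sigma}(y-a)^{\mu_a}$$
for a finite set $\Sigma\subset sR$. The group permutes the prime ideals $(y-a)$, and this defines its action on $\Sigma$. The stabilizer of $(y-a)$ acts trivially on the quotient ring $R$. It is therefore an inertia group, and is cyclic by (F3).

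Consider the $R$-linear map
$$\Lambda\big((x_a)_a\big)=\sum_a x_a\prod_{b\ne a}(y-b)^{\mu_b}$$
from tuples of polynomials with $\deg x_a<\mu_a$ to polynomials of degree less than $\deg F^0$. By partial fractions it is invertible over $R[1/s]$. Choose $\ell\geq1$ so that $s^\ell\Lambda^{-1}$ is defined over $R$, and so that $(a-b)^{\mu_a\mu_b}$ divides $s^\ell$ whenever $a\ne b$.

Next choose a multiple $L$ of $m$ with $(s,y)^L\subset(F^0,s^{2\ell})$ in $R[[y]]$. Take $L$ larger than the orders of $t$ and $\Delta$ in $k[[y]]$. Make the substitution
$$u_j=s^Lu_j',\qquad v_j=t^Lv_j',$$
where $u'_j,v'_j$ have the weights of $u_j,v_j$. Then $A'/(\mathbf u')=A/(\mathbf u)$ equivariantly. So $A'$, with $Ss^L$, $t^{L+1}$ and $c$, is an $r$-frame. Property (S2) persists. We check (S3) and (S1).

In $A'$ we have $t\in(s,y)+t^L(\mathbf u')$, and hence $t\in(s,y)$. Consequently every $f\in A$ satisfies
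$$f\equiv f(y,\mathbf 0)\pmod{(s,y)^L(\mathbf u')A'}.$$
This gives (S3). It also shows that $\Delta$ is a unit times $F^0$ modulo $s^{2\ell}(\mathbf u')$.

Put $O=R[[\mathbf u']]$. By uniqueness in the Weierstrass preparation theorem over $O/s^{2\ell}(\mathbf u')$, the Weierstrass polynomial of $\Delta$ over $O$ is $F^0+s^{2\ell}D$, where $D\in(\mathbf u')O[y]$ has degree less than $\deg F^0$.

We factor this polynomial as $\prod_aF_a$, with $F_a=(y-a)^{\mu_a}+s^\ell x_a$ and $\deg x_a<\mu_a$. Expanding gives
$$\prod_aF_a=F^0+s^\ell\Lambda(x)+s^{2\ell}Q(x),$$
where $Q$ is a polynomial map over $R$ all of whose terms have degree at least $2$. So we must solve
$$x=s^\ell\Lambda^{-1}(D-Q(x)).$$
Iteration from $x=0$ converges $(\mathbf u')$-adically to a solution with coefficients in $(\mathbf u')O$.

For $a\ne b$, the resultant of $F_a$ and $F_b$ is congruent to $\pm(a-b)^{\mu_a\mu_b}$ modulo $s^\ell(\mathbf u')$. It is therefore a unit in $O[1/s]$, which proves comaximality.

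Finally, $A'$ is factorial. Up to a unit, $F_a$ is the product, with multiplicities, of those prime factors of $\Delta$ whose reductions modulo $\mathbf u'$ lie in $(y-a)$. Since $G$ preserves $\Delta$ and $(\mathbf u')$, it follows that $g(F_a)A'=F_{ga}A'$. ∎

The following standard fact controls the error terms.

**Lemma 4.4.** *Let $G$ act on a $k$-algebra $A$ that is a domain, and let $0\ne\Delta=\sum_g g(\omega)$ with $\omega\in A$. For $i=1,2$ and $\nu\ge0$, every $i$-cocycle with values in $\Delta^{\nu+1}A(e)$ is the coboundary of a cochain with values in $\Delta^\nu A(e)$.*

*Proof.* Divide the cocycle by $\Delta^{\nu+1}$ to get a cocycle $b$ with values in $A(e)$. The cocycle identity gives $\Delta b=\partial b'$, where
$$b'=-\sum_h h(\omega)\,b(h)\quad(i=1),\qquad b'(g)=\sum_h (gh)(\omega)\,b(g,h)\quad(i=2).$$
Multiply by $\Delta^\nu$. ∎

## 5. A cocycle on the ramification locus

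Let $G$ satisfy (a) and (b), with $P\ne1$. Let $Z\subset P$ be a minimal normal subgroup of $G$. It is central in $P$. By (b), we may identify $Z$ with an additive subgroup of $k$ in one of two ways:

* $Z=\mathbb F_p$ with trivial conjugation action. In this case put $\epsilon=0$.
* $m>1$ and $Z=V_\chi$, with $g$ acting by multiplication by $\chi(g)$. In this case put $\epsilon=1$.

Expressions such as $\epsilon z+\beta z^p$ are computed using this identification. Fix $e\ge1$ with $e\equiv1-\epsilon p\pmod m$. In any $k$-algebra $A$ with $G$-action,
$$z\mapsto\epsilon\alpha z+\beta z^p\ \text{ is an equivariant homomorphism }Z\to A(1)\tag{2}$$
whenever $\alpha$ has weight $0$ and $\beta$ has weight $e$.

Let $\Sigma$ be a finite $G/Z$-set with cyclic stabilizers, and let $H_a\subset G$ be the stabilizer of $a\in\Sigma$. Let $E=k^\Sigma$, with $(g\phi)_{ga}=\phi_a$.

**Lemma 5.1.** *There are $\gamma\in E$ of weight $e$ and $\kappa\in Z^1(G,E(1))$ such that:*

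1. *$\kappa(z)=\epsilon z+\gamma z^p$ for $z\in Z$.*
2. *For all $g\in G$ and $a\in\Sigma$ there is $z\in Z$ with $\kappa(g)_a=\kappa(z)_a$.*
3. *If $J\subset H_a$ is a subgroup and $\kappa(z)_a=0$ for all $z\in J\cap Z$, then $J$ is cyclic.*

*Proof.* Take one point $a$ in each orbit. We choose a cyclic subgroup $K\subset H_a$ with $H_a=ZK$, and a scalar $\gamma_a\in k$, so that
$$\lambda_a(z)=\epsilon z+\gamma_az^p$$
has kernel $Z\cap K$ on $Z$. We also arrange that $\gamma_a=0$ unless $H_a\subset P$.

*Case 1: $H_a\subset P$.* Let $K$ be generated by any lift of a generator of $H_a/Z$. Then $Z\cap K$ has order $1$ or $p$. If it is trivial, take $\gamma_a=1-\epsilon$. If it is $\mathbb F_pz_0$ with $z_0\ne0$, take $\gamma_a=-\epsilon z_0^{1-p}$.

*Case 2: $H_a\not\subset P$ and $\epsilon=1$.* Choose $K$ in the same way. Its generator acts on $Z$ by a scalar different from $1$ and centralizes $Z\cap K$. So $Z\cap K$ is trivial. Take $\gamma_a=0$.

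*Case 3: $H_a\not\subset P$ and $\epsilon=0$.* The group $H_a$ is abelian, since $Z$ is central and $H_a/Z$ is cyclic. It contains an element $x\ne1$ of order prime to $p$, which is conjugate into $C$ by the Schur–Zassenhaus theorem. By (a), $H_a\cap P\subset C_P(x)$ is cyclic. Hence $H_a$ is cyclic. Take $K=H_a$ and $\gamma_a=0$.

In each case, a subgroup $J\subset H_a$ with $J\cap Z\subset K$ is cyclic. This is clear in Case 3. If $Z\cap K$ is trivial, then $J$ embeds in $H_a/Z$. There remains Case 1 with $|Z\cap K|=p$. Then $H_a=ZK$ is an abelian $p$-group whose elements of order $p$ all lie in $Z$. So $J$ has at most one subgroup of order $p$, and is cyclic.

Extend $\gamma$ to $\Sigma$ by $\gamma_{ga}=\chi(g)^e\gamma_a$. This is well defined, because either $\gamma_a=0$ or $\chi$ is trivial on $H_a$. The element $\gamma$ has weight $e$. By (2), $\lambda(z)=\epsilon z+\gamma z^p$ defines an equivariant map $Z\to E(1)$. Write $\lambda_a$ for its components, now for all $a\in\Sigma$. Then
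$$M=\prod_{a\in\Sigma}\lambda_a(Z)$$
is a $G$-submodule of $E(1)$. It is the product, over the orbit representatives $a$, of the modules coinduced from the $H_a$-modules $\lambda_a(Z)\subset k(1)$.

For each representative, define $\kappa_a:H_a\to\lambda_a(Z)$ by $\kappa_a(zx)=\lambda_a(z)$ for $z\in Z$ and $x\in K$. This is well defined because $\lambda_a$ kills $Z\cap K$. It is a cocycle because $\lambda_a$ is $H_a$-equivariant. By Shapiro's lemma there is $\kappa\in Z^1(G,M)$ whose $a$-component on $H_a$ is cohomologous to $\kappa_a$ for every representative $a$.

The group $Z$ acts trivially on $M$. Hence coboundaries vanish on $Z$, and $\kappa|_Z$ is a $G$-equivariant homomorphism. It agrees with $\lambda$ at the representatives, so $\kappa|_Z=\lambda$. This proves part 1. Part 2 holds because $\kappa$ takes values in $M$. Part 3 was proved above for the representatives, and follows in general by conjugation. ∎

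## 6. Proof of Theorem 4.2

We use induction on $|P|$, for all $r$ simultaneously.

If $P=1$, let $C$ act on $R[[y,\mathbf u]]$ so that $y$ has weight $p^r$ and $\mathbf u$ has the weights in (F1). Take $c=0$, $S=1$ and $t=y^i$, where $i\ge1$ and $ip^r\equiv1\pmod m$.

Now let $P\ne1$. Choose $Z,\epsilon,e$ as in §5, and write $|Z|=p^n$ and $\bar G=G/Z$. Condition (b) passes to $\bar G$. So does (a), because $C_P(x)$ surjects onto $C_{P/Z}(x)$ when $x$ has order prime to $p$.

By induction and Lemma 4.3, $\bar G$ has a separated $(r+n)$-frame. Denote its data by
$$A=R[[y,\mathbf u]],\quad S,\quad t,\quad c,\quad \Delta,\quad \Sigma,\quad F_a,$$
and its additive polynomial by $\bar\Phi$. Let $G$ act on $A$ through $\bar G$, and inflate $c$ to $G$. Let $\gamma,\kappa$ be given by Lemma 5.1. We construct an $r$-frame for $G$.

### Step 1. Lifting the cocycle $\kappa$

By (S1) and the Chinese remainder theorem, there is an equivariant map
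$$E\longrightarrow A[1/s]/(\Delta^4)=\prod_aA[1/s]/(F_a^4),\qquad\phi\mapsto(\phi_a)_a.$$
The prime element $s$ does not divide $\Delta$, so $A/(\Delta^4)$ is a subring of the target. Choose $N\ge0$ such that the image of $E$, multiplied by $s^N$, lies in this subring. Then $\phi\mapsto s^N\phi$ is a $k[G]$-linear map $E\to A/(\Delta^4)$. Put $S_1=Ss^{N+2}$.

Lift $s^N\gamma$ to $A$. The coboundary of this lift in $A(e)$ takes values in $\Delta^4A$. By Lemma 4.4 for $\bar G$, we can correct the lift to an element $\tilde\gamma$ of weight $e$ with $\tilde\gamma\equiv s^N\gamma\pmod{\Delta^3}$. Define
$$\eta(z)=\epsilon S_1z+\big(Ss^2\tilde\gamma+t^e\Delta^3\big)z^p\qquad(z\in Z).\tag{3}$$
By (2), $\eta:Z\to A(1)$ is an equivariant homomorphism. It satisfies $\eta(z)\equiv S_1\kappa(z)\pmod{\Delta^3}$.

Choose a function $d_1:G\to A$ with
$$d_1(1)=0,\qquad d_1(zg)=\eta(z)+d_1(g),\qquad d_1(g)\equiv S_1\kappa(g)\pmod{\Delta^3}$$
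for $z\in Z$ and $g\in G$. This is done by choosing lifts on coset representatives of $Z$. In $A(1)$, the coboundary
$$\partial d_1(g,h)=d_1(g)+g*d_1(h)-d_1(gh)$$
takes values in $\Delta^3A$. By the equivariance of $\eta$, it depends only on the images of $g$ and $h$ in $\bar G$.

Lemma 4.4 gives $d_2:\bar G\to\Delta^2A$ with $\partial d_2=\partial d_1$. Evaluating at $(1,1)$ shows that $d_2(1)=0$. Thus $d=d_1-d_2$ lies in $Z^1(G,A(1))$, and
$$d|_Z=\eta,\qquad d(g)\equiv S_1\kappa(g)_a\pmod{F_a^2A[1/s]}\quad(g\in G,\ a\in\Sigma).\tag{4}$$

### Step 2. The Moore polynomial

Adjoin variables $\mathbf u'=(u'_j,v'_j)_{0\le j<r}$ with the weights required for an $r$-frame. Over $A[[\mathbf u']]$ define
$$\Phi(X)=X^{p^r}+\sum_{j<r}(Su'_j+tv'_j)X^{p^j},\qquad \Psi(X)=\prod_{z\in Z}\big(X-\Phi(\eta(z))\big).$$
The roots of $\Psi$ form an $\mathbb F_p$-vector space. So $\Psi$ is additive: it is the usual quotient of two Moore determinants.

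The map $\Phi\circ\eta$ is equivariant for the twist by $p^r$. Hence the coefficient of $X^{p^j}$ in $\Psi$ has weight $p^r(p^n-p^j)$. It follows that
$$\Psi(\Phi(X))=X^{p^{r+n}}+\sum_{j<r+n}b_jX^{p^j},$$
where $b_j$ has weight $p^{r+n}-p^j$.

Let $B$ be the ring of $P$-invariants in $A[[\mathbf u']]$. Let $\mathfrak n$ be the intersection of $B$ with the square of the maximal ideal of $A[[\mathbf u']]$, and put $\mathfrak b=S\mathfrak n+t\mathfrak n$. This is an ideal of $B$.

By (3), $\eta(z)\in\mathfrak b$ for all $z$, so $\Psi\equiv X^{p^n}\pmod{\mathfrak b}$. Also $(Su'_j+tv'_j)^{p^n}\in\mathfrak b$. Therefore every $b_j$ lies in $\mathfrak b$, and we can write
$$b_j=S\alpha_j+t\beta_j,\qquad\alpha_j,\beta_j\in\mathfrak n.$$
After applying the weight projectors, we may assume that $\alpha_j$ and $\beta_j$ have the weights of $u_j$ and $v_j$.

Make the substitution $u_j=\alpha_j$, $v_j=\beta_j$ for $j<r+n$. We obtain an equivariant map $A\to A'=R[[y,\mathbf u']]$, and over $A'$ we have
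$$\bar\Phi=\Psi\circ\Phi.\tag{5}$$
By (S3), each of $t$ and $\Delta$ is still a unit times a power of $y$ modulo $s$. In particular, both have nonzero image in $A'/(s,\mathbf u')=k[[y]]$.

### Step 3. The error term is small

Consider the cocycle $\bar\Phi\circ d\in Z^1(G,A'(p^{r+n}))$. By (5), $\bar\Phi(\eta(z))=0$ for all $z\in Z$. So this cocycle vanishes on $Z$ and is inflated from $\bar G$.

Fix $g\in G$ and $a\in\Sigma$. By (4) and part 2 of Lemma 5.1, there is $z\in Z$ with $d(g)\equiv\eta(z)$ modulo $F_a^2A'[1/s]$. Hence $\bar\Phi(d(g))\in F_a^2A'[1/s]$. These ideals are pairwise comaximal, and the prime element $s$ does not divide $\Delta$ in $A'$. Therefore
$$\bar\Phi(d(g))\in\Delta^2A'[1/s]\cap A'=\Delta^2A'.$$
By Lemma 4.4 for $\bar G$ acting on $A'$, we have $\bar\Phi\circ d=\partial w$ for some $w\in\Delta A'\subset\mathfrak m_{A'}^2$.

Put $y_1=y+w$ and $c'=c+d$. Then $A'=R[[y_1,\mathbf u']]$. By (F2) for $\bar G$ and (5),
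$$\chi(g)^{p^{r+n}}g(y_1)-y_1=\Psi\big(\Phi(c'(g))\big)\qquad(g\in G).\tag{6}$$

### Step 4. The new layer

Set
$$A''=A'[Y]/(\Psi(Y)-y_1).$$
This ring is finite and free over $A'$. It is local, since $\Psi\equiv Y^{p^n}$ modulo $\mathfrak m_{A'}$. As $y_1=\Psi(Y)$ is divisible by $Y$, the maximal ideal of $A''$ is generated by $s,Y,\mathbf u'$. Since $\dim A''=\dim A'$, we conclude that
$$A''=R[[Y,\mathbf u']].$$

Extend the action of $G$ from $A'$ to $A'[Y]$ by
$$\chi(g)^{p^r}g(Y)=Y+\Phi(c'(g)).\tag{7}$$
This defines an action because $\Phi\circ c'$ is a cocycle in $A'(p^r)$. By (6), the element $\Psi(Y)-y_1$ has weight $p^{r+n}$. So the action descends to $A''$.

We claim that $(A'',S,t,c')$ is an $r$-frame for $G$. Condition (F2) is (7). The ring $k[[Y]]=A''/(s,\mathbf u')$ is free over $k[[y]]=A'/(s,\mathbf u')$. So $t$ and $\Delta$ have nonzero images in $k[[Y]]$, and (F1) follows. It remains to prove (F3).

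### Step 5. The action is generically cyclic

*Faithfulness.* If $g\notin Z$, then $g(y)-y$ divides $\Delta$, so $g$ acts nontrivially on $k[[Y]]$. For $z\in Z$, equation (7) gives
$$z(Y)-Y=\Phi(\eta(z))\equiv\eta(z)^{p^r}\pmod{\mathbf u'}.\tag{8}$$
By (3), $\eta(z)\equiv t^e\Delta^3z^p\pmod s$. This is nonzero in $k[[Y]]$ for every nontrivial $z$. Thus $G$ acts faithfully on $k[[Y]]$.

*Inertia.* Let $\mathfrak q$ be a prime of $A''$ containing $\mathbf u'$ but not $s$. Let $J=I(\mathfrak q)$, and let $\mathfrak p$ be the preimage of $\mathfrak q$ in $A$. Then $J$ maps into $I(\mathfrak p)\subset\bar G$, and $S_1\notin\mathfrak p$. By (8),
$$\eta(z)\in\mathfrak p\qquad\text{for all }z\in J\cap Z.\tag{9}$$

Suppose first that $\Delta\notin\mathfrak p$. By (S2), $I(\mathfrak p)$ is trivial, so $J\subset Z$. If $\epsilon=0$, then $|J|\le|Z|=p$. If $\epsilon=1$, then (3) and (9) show that the elements of $J\subset k$ are roots, in the domain $A/\mathfrak p$, of a polynomial of degree at most $p$ with nonzero linear coefficient $S_1$. Again $|J|\le p$. So $J$ is cyclic.

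Suppose next that $\Delta\in\mathfrak p$. By (S1), $\mathfrak p$ contains $F_a$ for exactly one $a\in\Sigma$. Since $J$ stabilizes $\mathfrak p$, we have $J\subset H_a$. For $z\in J\cap Z$, equations (4) and (9) give $S_1\kappa(z)_a\in\mathfrak p$. As $\kappa(z)_a\in k$, it must be zero. By part 3 of Lemma 5.1, $J$ is cyclic.

This proves (F3) and completes the proof of Theorem 4.2. ∎

**Proof of Theorem A.** Necessity was proved in §2. If (a) and (b) hold, Theorem 4.2 with $r=0$ gives a generically cyclic action of $G$. Its reduction is a faithful action on $k[[y]]$, which lifts over a finite extension of $W(k)$ by Proposition 3.1. ∎
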